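\documentclass[10pt]{amsart}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsthm,amsmath,amssymb,slashed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\ns{\slashed{\nabla}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\LL{\mathcal{L}}
\def\Q{\mathcal{Q}}
\def\fa{\mathfrak{a}}
\def\fq{\mathfrak{q}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\jb{\langle s,\eta\rangle}
\def\Ur{\mathring{U}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title[Riemann Configurations without Higher Order Compatibility Conditions]{Multi-Dimensional Structural Stability and Instability of Riemann Configurations of Gas Dynamics without Higher Order Compatibility Conditions}
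\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the isentropic compressible Euler equations in any dimension $d\geq2$, we solve the Riemann problem with piecewise smooth data and a curved interface in the configurations \emph{rarefaction-rarefaction}, \emph{shock-rarefaction} and \emph{shock-shock}. The only compatibility condition is the continuity of the tangential velocity. The higher order conditions of earlier work are replaced by a weak discontinuity along a free material surface. The remaining condition cannot be dropped: in each configuration there are arbitrarily small smooth perturbations of the planar data which have no piecewise smooth solution on any time interval. For configurations containing a rarefaction wave and a vortex sheet, the same non-existence holds whenever $d\geq3$, and for $d=2$ whenever the supersonic condition fails.
\end{abstract}
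\maketitle
\tableofcontents

\section{Introduction}

When two states of a gas meet along a hypersurface, one expects the jump to be resolved at each point as in the one-dimensional Riemann problem. A shock ($S$) or a centered rarefaction wave ($R$) leaves on either side, and a vortex sheet ($V$) stays between them. Luo and Yu \cite{LY1,LY2} justified this picture for irrotational perturbations of the planar $R$-$R$ configuration in two dimensions. Jia and Luo \cite{JL} allowed vorticity and treated the configurations $R$-$R$, $S$-$R$ and supersonic $R$-$V$-$R$.

The $R$-$R$ and $S$-$R$ theorems of \cite{JL} require compatibility conditions up to a large order $N_0$. The condition of order zero is the continuity of the tangential velocity. The condition of order $j\geq1$ prescribes the $j$-th normal derivative of the tangential velocity on one side in terms of the other data. A general smooth perturbation violates all of them.

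The present paper determines which of these conditions are needed for a piecewise smooth solution. None of the conditions of positive order is needed. This holds in every dimension, for large data and curved interfaces, and also for two shocks. The condition of order zero is needed, and so is the supersonic condition in the $R$-$V$-$R$ theorem.

\subsection{Review of the Riemann problem}
We consider
\begin{equation}\label{euler}
\partial_t\rho+\dv(\rho v)=0,\qquad \partial_t(\rho v)+\dv(\rho v\otimes v)+\nabla p(\rho)=0,
\end{equation}
where $p$ is smooth on $(0,\infty)$, $p'>0$ and $p''\geq0$. This includes $p=k_0\rho^\gamma$ for all $\gamma\geq1$. Let $c=\sqrt{p'}$, let $h$ be the enthalpy, $h'=c^2/\rho$, and put $U=(h,v)$. Classical solutions satisfy
\begin{equation}\label{quasi}
\partial_tU+A(U,\nabla)U=0,\qquad A(U,\nu)=(v\cdot\nu)I+\begin{pmatrix}0&c^2\nu^T\\ \nu&0\end{pmatrix}.
\end{equation}
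A symmetrizer is $A_0=\mathrm{diag}(c^{-2},I)$. The largest eigenvalue of $A(U,\nu)$ is $\lambda=v\cdot\nu+c|\nu|$. Its right and left eigenvectors are normalized by $d_U\lambda\cdot R=1$ and $\ell R=1$.

Take two constant states separated by a plane with normal $n$. Unless vacuum forms, the Riemann solution has a middle density $\rho_m$, sound speed $c_m$ and normal velocity $u_m$. The wave on the side $\pm$ is a shock if $\rho_m>\rho_\pm$ and a rarefaction wave if $\rho_m\leq\rho_\pm$. Neither wave changes the tangential velocity $v^\top=v-(v\cdot n)n$. We call $|v_+^\top-v_-^\top|$ the \emph{slip}.

\subsection{Assumptions on the initial data}
The gas fills $\mathbb R^d$ or $\mathbb R\times\mathbb T^{d-1}$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $\Gamma$ be a smooth compact connected hypersurface dividing this space into two sides $\pm$, with unit normal $n$ pointing to the side $+$. Near $\Gamma$ we write $x=y+rn(y)$ with $y\in\Gamma$, and $\nabla=n\partial_r+\ns$. A front $r=\phi(t,y)$ has spatial normal $N=n-\ns\phi$. It is \emph{material} if $\partial_t\phi=v\cdot N$.

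\begin{definition}\label{def:data}
The data $U^0_\pm$ are {\bf admissible} if they satisfy the following assumptions.
\begin{itemize}
\item[1)] {\bf (smoothness)} On each side they are smooth up to $\Gamma$ and bounded with all derivatives, and the density stays in a compact subset of $(0,\infty)$.
\item[2)] {\bf (configuration)} At every $y\in\Gamma$, the Riemann problem for $U^0_\pm(y)$ in the direction $n(y)$ has no vacuum. Each side is either of type $S$, meaning $\rho_m>\rho_\pm$ on all of $\Gamma$, or of type $R$, meaning $\rho_m\leq\rho_\pm$ on all of $\Gamma$.
\end{itemize}
\end{definition}

\begin{definition}\label{def:sol}
A {\bf piecewise $C^k$ solution} on $[0,T]$ takes the given data and has fronts $\phi^e_-\leq\phi_-<\phi_V<\phi_+\leq\phi^e_+$ for $t>0$. The fronts belong to $C^k([0,T]\times\Gamma)$, vanish at $t=0$, and have the following properties.
\begin{itemize}
\item[1)] In the two exterior regions and the two middle regions $\phi_-\leq r\leq\phi_V$, $\phi_V\leq r\leq\phi_+$, $U$ is a solution of class $C^k$ up to the boundary, including $\Gamma$, with bounded derivatives.
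\item[2)] On a side of type $S$, $\phi_\pm=\phi^e_\pm$ is a Lax shock. On a side of type $R$, these two fronts are characteristic for the corresponding acoustic family and $U$ is continuous across them. Between them $U$ is a solution and the restriction of a $C^k$ function of $(t,r/t,y)$.
\item[3)] The front $V=\{r=\phi_V\}$ is material on both sides, and $p$ is continuous across it.
\item[4)] At $t=0$, the speeds of the fronts and the values of the pieces are those of the Riemann solution at $y$.
\end{itemize}
\end{definition}

Such a solution is an entropy solution of \eqref{euler}.

\medskip
{\bf (Rough statement of the main results)} Admissible data with zero slip always have a piecewise smooth solution. Data with arbitrarily small non-zero slip may have none.

\subsection{Previous Works}

\textbf{Single waves.} Shock fronts were constructed by Majda \cite{Ma1,Ma2}; see also \cite{Me2,BS}. Rarefaction waves were constructed by Alinhac \cite{Al}, gradient waves by Sabl\'e-Tougeron \cite{ST}, and supersonic vortex sheets in two dimensions by Coulombel and Secchi \cite{CS}. Estimates without loss of derivatives in the rarefaction region are due to \cite{LY1,JL}. Rarefaction waves reaching vacuum are treated in \cite{JL2}.

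\textbf{Several waves.} Harabetian \cite{Ha} treated piecewise analytic data. For smooth data, two shocks were studied by M\'etivier \cite{Me1} and Bui and Li \cite{BL}, a shock and a rarefaction wave by Li \cite{Li1}, and genuinely nonlinear systems by B\'ezard \cite{Be}. Chen and Li \cite{CL} treated a shock, a supersonic vortex sheet and a rarefaction wave in two dimensions. They observed that a formal solution exists without higher order conditions once a contact front is present; see also \cite{Li2}. Lemma \ref{lem:formal} is a version of their observation. The vortex sheet theory does not apply at zero slip, which is a limit of unstable states, and it does not apply when $d\geq3$.

\textbf{Instability.} The linear instability of compressible vortex sheets goes back to \cite{Mi,FM}. Xie and Zhao \cite{XZ} proved nonlinear ill-posedness in the sense of Hadamard for a single two-dimensional sheet with Mach number between a small constant and $\sqrt2$. Theorem \ref{thm:non} below proves non-existence, for the full Riemann configuration.

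\section{Main theorems}

\subsection{Existence and structural stability}

\begin{theorem}\label{thm:main}
Let $d\geq2$ and $k\geq2$.
\begin{itemize}
\item[(a)] Admissible data with zero slip on $\Gamma$ have a piecewise $C^k$ solution on some interval $[0,T]$. This solution is continuous across $V$.
\item[(b)] Let $\Gamma=\{x_1=0\}\subset\mathbb R\times\mathbb T^{d-1}$. Let $\Ur_\pm$ be constant states with zero slip, no vacuum and $\rho_m\neq\rho_\pm$. For every $t^*>0$ there are $N_0,\varepsilon_0,C$ with the following property. If admissible data with zero slip satisfy $\|U^0_\pm-\Ur_\pm\|_{C^{N_0}}\leq\varepsilon\leq\varepsilon_0$, one can take $T=t^*$. The fronts and the pieces are within $C\varepsilon$ of the planar ones in $C^k$, in the variables of Definition \ref{def:sol}.
\end{itemize}
\end{theorem}

For $d=2$, part (b) removes the conditions of order $1,\dots,N_0$ from the $R$-$R$ and $S$-$R$ theorems of \cite{JL}. Such conditions only decide how smooth the solution is across $V$; see Proposition \ref{prop:role}. For a gas at rest, $\rho_m$ lies strictly between two distinct densities. Part (a) therefore solves the explosion problem for any shape and any density profile.

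\begin{corollary}
Suppose that $v=0$ initially, that the density is as in Definition \ref{def:data}, 1), and that its jump vanishes nowhere on $\Gamma$. Then there is a local piecewise $C^k$ solution with one shock and one rarefaction wave.
\end{corollary}

\subsection{Non-existence}

\begin{theorem}\label{thm:non}
Let $\Gamma=\{x_1=0\}\subset\mathbb R\times\mathbb T^{d-1}$, and let $\Ur_\pm$ be constant states with no vacuum and $\rho_m\neq\rho_\pm$. Assume one of the following.
\begin{itemize}
\item[1)] At least one wave is a rarefaction wave, and either $d\geq3$, or $d=2$ and the slip is at most $2\sqrt2\,c_m$.
\item[2)] Both waves are shocks, and the slip is below a positive constant determined by $p$, $\rho_\pm$ and $\rho_m$.
\end{itemize}
Then there is an integer $k$ such that, for all $N_0$ and $\varepsilon>0$, some admissible data with $U^0_\pm-\Ur_\pm$ of bounded support and $\|U^0_\pm-\Ur_\pm\|_{C^{N_0}}\leq\varepsilon$ have no piecewise $C^k$ solution on any interval $[0,T]$.
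\end{theorem}

Zero slip is included in both cases. Hence the hypothesis on the slip of the data cannot be removed from Theorem \ref{thm:main} in any configuration. The supersonic hypothesis of \cite{JL} says that the slip exceeds $2\sqrt2\,c_m$, so it cannot be weakened even to equality.

\begin{remark}
We do not treat vacuum, shocks whose strength vanishes somewhere on $\Gamma$, or two shocks with large slip. As in \cite{LY2,JL}, the data have more derivatives than the solution. Theorem \ref{thm:non} does not exclude rough weak solutions.
\end{remark}

\subsection{Ideas of the Proof}
\begin{itemize}
\item \textbf{The rarefaction waves.} As in \cite{LY2,JL}, each fan is first attached to the exterior flow, and its inner boundary is found afterwards. We start from a formal solution, as in \cite{Al}, and make its error vanish to infinite order on the outer characteristic. The correction then solves a Cauchy problem. This reduction is Rendall's \cite{Re}.
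\item \textbf{The middle region.} We use Lagrangian coordinates near $V$ only. The velocity then stays continuous across $V$ at each linear step. Material derivatives produce no interface terms, and a div-curl estimate recovers the other derivatives, as in free boundary problems \cite{Lin}. Near a shock we use Majda's estimate. A weight $t^{-K}$ absorbs the coupling between the two zones.
\item \textbf{Non-existence.} We place wave packets of increasing frequency closer and closer to $\Gamma$, each of which excites the Kelvin--Helmholtz mode. Smoothness of the sheet would make the nonlinear terms negligible; compare the use of a priori smoothness in \cite{Me3}. Reflections from a shock give a functional equation of the kind used for the Richtmyer--Meshkov instability \cite{Fr}.
\end{itemize}

\subsection{Remark on constants}\label{sec:const}
A smooth function is \emph{flat} if all its derivatives vanish at $t=0$. We fix a smooth $\theta$ with $\theta=0$ on $[0,1]$ and $\theta=1$ on $[2,\infty)$. Statements about the side $+$ apply to the side $-$ after reversing $n$.

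Parts (a) and (b) of Theorem \ref{thm:main} are proved together. In (a) we decrease $T$ finitely many times. In (b) we keep $T=t^*$, and instead decrease $\varepsilon$ and increase $N_0$ finitely many times. In that case every object in Sections \ref{sec:fan} and \ref{sec:app} is within $O(\varepsilon)$ of its planar value in any prescribed $C^j$ norm, once $N_0$ is large. The only infinite processes are Borel sums. In these we fix the cutoffs of finitely many terms and choose the others so that the tail is at most $\varepsilon$ in $C^j$. By Taylor's formula the flat errors are then $O(\varepsilon t^K)$ in $C^j$, for any prescribed $j$ and $K$.

\section{The existence of rarefaction waves connected to the exterior data}\label{sec:fan}

Extend $U^0_\pm$ smoothly across $\Gamma$, and let $U^e_\pm$ be the smooth solutions with these data.

\subsection{A Fuchsian lemma}

\begin{lemma}\label{lem:fuchs}
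Let $X_i$ be smooth vector fields on a closed manifold $Y$. Consider
\[
t\partial_tW+\sum_iB_i(t,\cdot,W)X_iW+G(t,\cdot,W)W=f,
\]
with coefficients smooth for $0\leq t\leq T_0$ and $|W|\leq\delta_0$, and a common smooth symmetrizer for the $B_i$. If $f$ is flat, there is a flat solution on some interval $[0,T]$. One can take $T=T_0$ if the system is linear, or if $f$ is small in a sufficiently high $C^j$ norm. In the latter case each $C^k$ norm of $W$ is $O(\|f\|_{C^{j(k)}})$.
\end{lemma}

\begin{proof}
Replace $f$ by $\theta(t/\delta)f$ and solve with zero data at $t=\delta$. In the time $\log t$ the system is symmetric hyperbolic, and its coefficients are bounded with all derivatives. As long as $\|W\|_{C^1(Y)}\leq\delta_0$, the usual energy and Moser estimates give, for every $m$,
\[
\|W(t)\|_{H^m}\leq C_m\int_0^t(t/t')^{C_m}\|f(t')\|_{H^m}\frac{dt'}{t'} .
\]
The right side is $O(t^\infty)$ and independent of $\delta$. One value $m>1+\frac12\dim Y$ closes the $C^1$ bound if $T$ or $f$ is small. A linear system needs no such bound. Time derivatives are estimated from the equation, and we let $\delta\to0$ along a subsequence.
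\end{proof}

\subsection{Normal jets along a characteristic hypersurface}
Let $\phi$ and $U^\flat$ be smooth on $[0,T]\times\Gamma$, with $\phi(0,\cdot)=0$ and $\partial_t\phi=\lambda(U^\flat,N)$. Assume that for $t>0$, $U^\flat$ is the trace on $r=\phi$ of a smooth solution. In the variables $(t,u,y)$, where $u=(\phi-r)/t$, equation \eqref{quasi} becomes
\begin{equation}\label{blow}
\E(U):=t\partial_tU+M\partial_uU+tA(U,\ns)U=0,\qquad M=(\partial_t\phi-u)I-A(U,n-\ns\phi).
\end{equation}
For $u=0$ and $U=U^\flat$, the matrix $M$ has non-negative eigenvalues, kernel $\mathbb RR$ and range $\ker\ell$. In particular
\begin{equation}\label{charrel}
\ell\big(t\partial_tU^\flat+tA(U^\flat,\ns)U^\flat\big)=0 .
\end{equation}

\begin{lemma}\label{lem:jets}
Let $U$ be smooth in $(t,u,y)$ near $u=0$.
\begin{itemize}
\item[(i)] Let $j\geq1$. Suppose $\E(U)=O(t^{j+1})$ and $U|_{u=0}=U^\flat+t^j\beta(y)R+O(t^{j+1})$. Suppose also that $\partial_uU=-\iota R$ at $t=u=0$, with $\iota\in\{0,1\}$. Then $\beta=0$.
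\item[(ii)] Suppose $U|_{u=0}=U^\flat$ and $\E(U)$ is flat. Then one can add to $U$ a flat function, vanishing at $u=0$ and supported near $u=0$, so that $\E(U)$ also vanishes to infinite order at $u=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\ell(d_UA\cdot R)R=d_U\lambda\cdot R=1$. By \eqref{charrel}, the coefficient of $t^j$ in $\ell\E(U)|_{u=0}$ is $(j+\iota)\beta$.

(ii) Assume $\E(U)=u^je(t,y)+O(u^{j+1})$ with $\ell e=0$. For $j=0$ this is \eqref{charrel}. Choose a flat $b(t,y)$ with $(j+1)Mb=-e$ at $u=0$, and add $u^{j+1}(b+\beta R)$ to $U$, where $\beta=\beta(t,y)$. The new error is $u^{j+1}e'+O(u^{j+2})$, and
\[
\ell e'=t\partial_t\beta+t\,\ell A(U^\flat,\ns\beta)R+a_1\beta+a_2\beta^2+a_0 .
\]
Here the $a_i$ are smooth, $a_0$ is flat, and $a_2=0$ unless $j=0$. Lemma \ref{lem:fuchs} gives a flat $\beta$ with $\ell e'=0$. Only the first step can shorten the time interval. Sum the corrections with cutoffs in $u$, as in Borel's lemma. The series converges in $C^\infty$ and each term is flat, so the sum is flat.
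\end{proof}

\subsection{The fan and its inner boundary}
Let the side $+$ be of type $R$, and let $\phi^e_+$ solve $\partial_t\phi=\lambda(U^e_+,N)$ with $\phi(0,\cdot)=0$. We use \eqref{blow} for this front. Let $U_0(u,y)$ solve $\partial_uU_0=-R(U_0,n)$ with $U_0(0,y)=U^0_+(y)$. It reaches the middle state at a smooth value $u=g_0(y)\geq0$. Fix $\delta_1>0$ so that $U_0$ is defined for $-2\delta_1\leq u\leq g_0+2\delta_1$.

\begin{proposition}\label{prop:fan}
There is a smooth solution $U^R(t,u,y)$ of \eqref{blow} for $0\leq u\leq g_0+\delta_1$, equal to $U_0$ at $t=0$ and to $U^e_+$ at $u=0$. It has a smooth characteristic front
\[
H_+:\quad r=\phi_+:=\phi^e_+-tg(t,y),\qquad g(0,\cdot)=g_0,\quad g\geq0 .
\]
The Taylor coefficients of $U^R$ and $g$ at $t=0$ are determined recursively by those of $U^e_+$ along $\Gamma$.
\end{proposition}

\begin{proof}
{\bf Step 1: the formal solution.} Insert $\sum t^jU_j(u,y)$ in \eqref{blow}. At order $j\geq1$ we get
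\[
jU_j+M_0\partial_uU_j+(d_UA\cdot U_j)R=G_j,\qquad M_0=\lambda(U_0,n)I-A(U_0,n),
\]
where $G_j$ depends on earlier coefficients. Write $U_j=\beta R+U^\perp$ with $\ell U^\perp=0$. Applying $\ell$ gives $(j+1)\beta=\ell G_j-d_U\lambda\cdot U^\perp$. Since $M_0R=0$ and $M_0$ is invertible on $\ker\ell$, the other components form a regular linear ODE in $u$ for $U^\perp$. Its value at $u=0$ is read from the trace $U^\flat$ of $U^e_+$. By Lemma \ref{lem:jets}(i), the component along $R$ also agrees with that of $U^\flat$.

Take a Borel sum and correct its trace at $u=0$ by a flat function. Lemma \ref{lem:jets}(ii) then gives $U^a$ with trace $U^\flat$ such that $f=\E(U^a)\mathbf 1_{u\geq0}$ is smooth and flat.

{\bf Step 2: the correction.} Let $\chi\geq0$ equal $1$ for $-\delta_1\leq u\leq g_0+\delta_1$ and have support in $-2\delta_1<u<g_0+2\delta_1$. Put $\E'=\E-t\partial_t$ and regard $u$ as a variable on a large circle. Lemma \ref{lem:fuchs} gives a flat solution of
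\[
t\partial_tW+\chi\big(\E'(U^a+W)-\E'(U^a)\big)=-\chi f .
\]
For $-2\delta_1\leq u\leq0$, this is a linear system with principal coefficients evaluated at $U^a$ and right side $O(|W|)$. The energy flux through $u=0$ is outgoing, because $A_0M\geq0$ there. So the energy $E$ in this region satisfies $tE'\leq CE$, and flatness gives $E=0$. Thus $U^R=U^a+W$ has the required trace.

{\bf Step 3: the inner boundary.} Since $\lambda(U_0,n)=\partial_t\phi^e_+(0,y)-u$, we can write
\[
\lambda(U^R,n-\ns\phi^e_++t\ns g)=\partial_t\phi^e_+-u+t\Lambda(t,u,y,d_yg)
\]
with $\Lambda$ smooth. The front $u=g$ is characteristic exactly when $\partial_tg+\Lambda(t,g,y,d_yg)=0$. This equation is regular at $t=0$ and is solved by characteristics. The function $0$ is a solution, so $g$ satisfies a homogeneous linear transport equation. Hence $g\geq0$.
\end{proof}

\section{The approximate solution in the middle region}\label{sec:app}

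\subsection{The shock conditions}
For a shock on the side $+$, with $\nu=N/|N|$ and $\rho>\rho^e$, the Rankine--Hugoniot conditions read
\begin{equation}\label{RH}
v=v^e+\mathsf f\,\nu,\qquad \frac{\partial_t\phi}{|N|}=v^e\cdot\nu+\frac{\rho\,\mathsf f}{\rho-\rho^e},\qquad \mathsf f^2=(p-p^e)\Big(\frac1{\rho^e}-\frac1\rho\Big).
\end{equation}
Consider a planar shock, normalized so that $\rho=c=1$ and $v=0$ behind it. Let $\sigma\in(0,1)$ be its speed and $\varrho=1/\rho^e>1$. Then $\mathsf f=(\varrho-1)\sigma$, and by convexity
\begin{equation}\label{convex}
\sigma^2\varrho=[p]/[\rho]\leq1 .
\end{equation}
For perturbations $(h,v_1,v')$ of the state and $\psi$ of the front, \eqref{RH} linearizes to
\begin{equation}\label{linRH}
v_1=ah+g_1,\quad v'=-\mathsf f\nabla\psi+g',\quad \partial_t\psi=eh+g_0,\qquad a=\frac{1+\sigma^2}{2\sigma},\quad e\,\mathsf f=\frac{\varrho(1-\sigma^2)}2 .
\end{equation}
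The $g$'s are linear in the exterior perturbation. If that perturbation is $(0,\dot v_1,\dot v')$, then $g_1=g_0=\dot v_1$ and $g'=\dot v'$.

\subsection{The formal solution}

\begin{lemma}\label{lem:formal}
For admissible data with any slip, the conditions of Definition \ref{def:sol} have a unique solution in formal power series for the two middle states, $\phi_V$ and the shock fronts. It is determined order by order. If the slip is zero, then $[U]=0$ on $V$ to all orders.
\end{lemma}

\begin{proof}
Suppose the states are known up to degree $j-1$ in $(t,r)$ and the fronts up to degree $j$, where $j\geq1$. Fix $y$ and put $X=(r-u_mt)/c_m$. By \eqref{quasi}, the parts of degree $j$ of $h/c_m+v\cdot n$, $h/c_m-v\cdot n$ and $v^\top$ on the side $\pm$ are known polynomials plus, respectively,
\[
\alpha_\pm(X-t)^j,\qquad \beta_\pm(X+t)^j,\qquad \tau_\pm X^j .
\]
The conditions $[h]=0$ and $[v]\cdot N=0$ on $V$ prescribe $\alpha_+-\alpha_-$ and $\beta_+-\beta_-$.

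If the side $+$ is of type $S$, then \eqref{linRH} prescribes $\tau_+$ and $\beta_+-\mu_+\alpha_+$, where
\[
\mu_+=\frac{1-a}{1+a}\Big(\frac{\sigma-1}{\sigma+1}\Big)^j .
\]
If it is of type $R$, matching the last two quantities with $U^R$ on $H_+$ prescribes $\tau_+$ and $\beta_+$, and we put $\mu_+=0$. The first quantity then matches by Lemma \ref{lem:jets}(i) with $\iota=0$. In the same way the side $-$ prescribes $\tau_-$ and $\alpha_--\mu_-\beta_-$. Since $|\mu_+\mu_-|<1$, this system has a unique solution. The equations for the speeds then give the terms of degree $j+1$ of the fronts.

On $V$, the momentum equations give $(\partial_t+v_+\cdot\nabla)[v]+([v]\cdot\nabla)v_-=-[\nabla h]$. The right side is parallel to $N$. Let the slip be zero, and let $t^jb(y)$ be the first non-zero term of $[v]$, so that $j\geq1$. Then $jb$ is parallel to $n$, while $[v]\cdot N=0$ gives $b\cdot n=0$. Hence there is no such term.
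\end{proof}

\subsection{The reference domain}
Assume zero slip. Take Borel sums $U^a$, $\phi^a_V$, $\phi^a_\pm$, with $\phi^a_\pm=\phi_\pm$ on a side of type $R$. On the side $\pm$ of $V^a=\{r=\phi_V^a\}$ put
\[
z=\frac{r-\phi^a_V}{|\phi^a_\pm-\phi^a_V|},\qquad \Omega_\pm=\{0<t\leq T,\ 0<\pm z<z_\pm\},
\]
where $z_\pm=1$ for type $S$ and $z_\pm=2$ for type $R$. Let $f^a=tA_0(\partial_tU^a+A(U^a,\nabla)U^a)$, and let $g^a$ be the error in \eqref{RH}. Both are flat. A flat function of $(t,z,y)$ is smooth in $(t,x)$ on each $\overline{\Omega}_\pm$. By flat corrections we arrange:
\begin{itemize}
\item[$(\mathbf A_1)$] $U^a$ and $\nabla h^a$ are continuous across $V^a$, and $V^a$ is material for $v^a$.
\item[$(\mathbf A_2)$] On a side of type $R$, $U^a=U^R$ on $H_\pm$, and $f^a$ vanishes there to infinite order.
\end{itemize}
For $(\mathbf A_1)$, first remove the flat jump of $U^a$. Next add a flat multiple of $n$ to $v^a$ on both sides to make $V^a$ material. Now $t[\nabla h^a]=[f^a_v]$ is flat, where the subscript denotes the velocity component. Subtract $(r-\phi^a_V)[\partial_rh^a]$ from $h^a$ on the side $+$. All three corrections are cut off near $z=0$. It follows that
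\begin{equation}\label{fcont}
[f^a_v]=0\quad\text{on }V^a .
\end{equation}
For $(\mathbf A_2)$, correct the trace and apply Lemma \ref{lem:jets}(ii). Thus $f=f^a\mathbf 1_{|z|\leq1}$ is smooth and flat on each side.

\section{Energy estimates in the middle region}\label{sec:energy}

\subsection{Norms and linear theory}
Fix $s=k+d+3$. For $K\geq1$ and $Z\in\{t\partial_t,t\partial_{x_i}\}$ set
\[
\|W\|_m^2=\sum_{|\alpha|\leq m}\sum_\pm K^{2(m-|\alpha|)}\int_{\Omega_\pm}(T/t)^{2K}|Z^\alpha W|^2\frac{dt\,dx}{t^{d+1}} .
\]
On the lateral boundaries $z=\pm z_\pm$, define $|\cdot|_m$ in the same way, with $t\partial_t$, $t\partial_y$ and the measure $dt\,dy/t^d$.

The domain is covered, with bounded overlap, by cells of diameter comparable to their time $t_0$. In the variables $(\log t,z,y/t_0)$ these are unit cells, on which $U^a$ is bounded with all derivatives. The Sobolev inequalities on the cells give
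\begin{equation}\label{calc}
\begin{gathered}
K\|W\|_{m-1}\leq\|W\|_m,\qquad \|FW\|_m\lesssim\|F\|_{\max(m,s-1)}\|W\|_m\quad(m\leq s),\\
|Z^\alpha W|\lesssim(t/T)^K\|W\|_s\quad(|\alpha|\leq k).
\end{gathered}
\end{equation}
The usual composition estimates hold as well. All constants in this section are independent of $K$, and of $T$ in case (a).

We use two classical linear results.

\smallskip
$(\mathbf L_1)$ (\cite{Kr,Ma1}; see \cite{Me2} and \cite[Chapter 12]{BS} for Lipschitz coefficients.) Let $L=\partial_\tau+\sum B_i\partial_i$ be symmetrizable with constant multiplicities, on a half space with non-characteristic boundary. Let $\mathcal B(W,\psi)=\mathbf b\cdot\partial\psi+\mathbf mW$. Suppose the coefficients depend smoothly on a Lipschitz parameter, whose values lie in a compact set on which the uniform Lopatinskii condition holds. Then for $K\geq K_0$,
\[
K\|e^{-K\tau}W\|^2+|e^{-K\tau}(W,K\psi,\partial\psi)|^2\leq C\big(K^{-1}\|e^{-K\tau}LW\|^2+|e^{-K\tau}\mathcal B(W,\psi)|^2\big).
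\]
The norms are the interior and boundary $L^2$ norms over $\tau\leq\tau_1$, for any $\tau_1$. The constants depend only on the compact set and the Lipschitz bound. For smooth coefficients, smooth sources vanishing in the past give a unique smooth solution vanishing in the past.

\smallskip
$(\mathbf L_2)$ (\cite{Gu,Se}.) The last statement also holds for a smooth symmetric hyperbolic system whose boundary matrix has constant rank on the boundary, with a homogeneous maximal non-negative boundary condition.

\smallskip
By \cite{Ma1}, an isentropic Lax shock satisfies the uniform Lopatinskii condition if $\sigma^2(\varrho-1)<1$. By rotation about the normal, the criterion is the same for all $d\geq2$. It holds here by \eqref{convex}, and it is an open condition.

\subsection{The equations in partially Lagrangian coordinates}
Let $\D=t(\partial_t+v^a\cdot\nabla)$. By $(\mathbf A_1)$, this field is continuous across $V^a$ and tangent to it. Hence it preserves continuity across $V^a$. Also $\D z=-z+O(t)$ in case (a), and $\D z=-z+O(\varepsilon)$ in case (b). Commuting with $Z^\alpha$ and integrating by parts on each side gives, for large $K$,
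\begin{equation}\label{transport}
K\|F\|_m\lesssim\|\D F\|_m\qquad(m\leq s),
\end{equation}
if $F$ vanishes near $t=0$ and near the lateral boundaries.

Let $\chi(z)=1$ for $|z|\leq\frac12$, with support in $|z|\leq\frac23$. Let $\chi_\pm(\pm1)=1$, with support in $\pm z\geq\frac34$. Given $W=(W_h,W_v)$, and a function $\psi_\pm(t,y)$ for each shock, define a displacement $\xi=\xi_V+\xi_S$ by
\begin{equation}\label{xi}
\D\xi_V=t\chi W_v,\qquad \xi_S=t\sum_{\rm shocks}\chi_\pm\psi_\pm n ,
\end{equation}
with zero initial and inflow values. Since $z\D z<0$ at $|z|=\frac23$, $\xi_V$ is supported in $|z|\leq\frac23$.

The state at the physical point $x+\xi(t,x)$ will be $U=U^a+W$. The physical derivatives are $\nabla^\xi=(I+\nabla\xi)^{-T}\nabla$ and $\partial_t^\xi=\partial_t-\partial_t\xi\cdot\nabla^\xi$. Put $\LL[U,\xi]=tA_0(U)(\partial^\xi_t+A(U,\nabla^\xi))$. For $|z|\leq\frac12$, \eqref{xi} gives $v-\partial_t\xi=(I+\nabla\xi)v^a$, and therefore
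\begin{equation}\label{lagr}
\LL[U,\xi]Y=\big(c^{-2}\D Y_h+t\dv^\xi Y_v,\ \D Y_v+t\nabla^\xi Y_h\big).
\end{equation}
On the front $r=\phi^a_\pm+t\psi_\pm$, \eqref{RH} takes the form $g^a+\mathcal B(W,\psi)+Q(W,\psi,Z\psi)=0$. Here $\mathcal B$ is linear in $(W,\psi,Z\psi)$, and $Q$ is smooth and at least quadratic.

Let $(\bar W,\bar w,\bar\psi)$ be given, where $\bar w$ is a function on the lateral boundaries. Assume that they vanish for small $t$ and that $\bar W$ is continuous across $V^a$. Let $\bar U=U^a+\bar W$, and define $\xi$ from $(\bar W,\bar\psi)$ by \eqref{xi}. Then $\xi$ is continuous across $V^a$, and so is $\bar N=\mathrm{cof}(I+\nabla\xi)N^a$, where $N^a$ is the normal of $V^a$. With $\theta=\theta(t/\delta)$, consider the linear problem
\begin{equation}\label{lin}
\begin{cases}
\LL[\bar U,\xi](U^a+W)=f^a-\theta f&\text{in }\Omega_\pm,\\
[W_h]=0,\quad[W_v]\cdot\bar N=0&\text{on }z=0,\\
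\mathcal B(W,\psi)=-\theta g^a-Q(\bar w,\bar\psi,Z\bar\psi)&\text{on }z=\pm1\text{ for type }S,\\
W=0&\text{on }z=\pm2\text{ for type }R,
\end{cases}
\end{equation}
with $(W,\psi)=0$ for small $t$. Define
\[
\bar\fn=K^{1/2}\|\bar W\|_s+|\bar w|_s+|\bar\psi|_{s+1},\qquad \fn=K^{1/2}\|W\|_s+|W|_s+|\psi|_{s+1}.
\]

\begin{proposition}\label{prop:energy}
There are $K_0,\delta_2,C_0>0$, independent of $\delta$, with the following property. If $K\geq K_0$, $\bar\fn\leq\delta_2$, and the barred functions are piecewise smooth, then \eqref{lin} has a piecewise smooth solution. It is continuous across $V^a$, and
\begin{equation}\label{mainest}
\fn\leq C_0\big(K^{-1/2}\bar\fn+\bar\fn^2+\|f\|_s+|g^a|_s\big).
\end{equation}
\end{proposition}

The proof occupies the rest of this section. Put $\fm=\|\bar W\|_s+|\bar\psi|_{s+1}+\|f\|_s$. By \eqref{xi} and \eqref{transport},
\begin{equation}\label{xiest}
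K\|\xi_V/t\|_s+K\|\nabla\xi_V\|_{s-1}+\|\D\nabla\xi_V\|_{s-1}\lesssim\|\bar W\|_s,\qquad \|\xi_S/t\|_{s+1}\lesssim|\bar\psi|_{s+1}.
\end{equation}

\subsection{Solvability and continuity of the velocity}
Multiply \eqref{lagr} by $\det(I+\nabla\xi)$. The boundary form on $z=0$ is then $2[W_hW_v\cdot\bar N]$. It has constant rank, and the transmission condition is maximal conservative, so $(\mathbf L_2)$ applies. At a shock, $(\mathbf L_1)$ applies. At $z=\pm2$ all characteristics enter the domain, and the estimate of $(\mathbf L_1)$ follows by integration by parts. On the support of the sources the three surfaces are a positive distance apart. By finite speed of propagation, the local solutions patch together over short time steps.

For $U=U^a+W$, \eqref{fcont} and \eqref{lagr} give $\D[v]=-t[\nabla^\xi h]$ on $z=0$. Since $[h]=0$, the right side is parallel to $\bar N$. Since $[v]\cdot\bar N=0$, we obtain $\D|[v]|^2=0$. Hence $[W]=0$.

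\subsection{Energy estimate away from the material front}
The coefficients contain $\partial\xi_V$, which has only $s-1$ derivatives. We therefore undo this displacement, which amounts to using Alinhac's good unknown \cite{Al}. Let $\Theta(t,x)=(t,x+\xi_V)$, and for $|z|\geq\frac15$ put $\dot W=U\circ\Theta^{-1}-U^a$.

On each cell, $\Theta$ is an $H^s$ diffeomorphism close to the identity, and it preserves $t$. So composition with $\Theta^{\pm1}$ is bounded for $\|\cdot\|_s$. In this region $\|U^a\circ\Theta-U^a\|_s\lesssim\|\xi_V/t\|_s$. Let $\zeta_1(z)$ equal $1$ for $|z|\geq\frac14$ and $0$ for $|z|\leq\frac15$. By \eqref{xiest},
\[
\|\dot W\|_s\lesssim\|W\|_s+K^{-1}\fm,\qquad \|W\|_{s,\,|z|\geq1/3}\lesssim\|\zeta_1\dot W\|_s+K^{-1}\fm .
\]
Put $\dot\LL=\LL[\bar U\circ\Theta^{-1},\xi_S]$. Its coefficients differ from those of $\LL[U^a,0]$ by $O(\|\bar W\|_s+|\bar\psi|_{s+1})$ in $\|\cdot\|_s$. Moreover $\dot\LL\dot W=(f^a-\theta f)\circ\Theta^{-1}-\dot\LL U^a$, so $\|\dot\LL(\zeta_1\dot W)\|_s\lesssim\fm+\|W\|_s$.

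Use a partition of unity subordinate to the cells. In an interior cell, commute with all derivatives of order at most $s$ and use the symmetrizer. In a boundary cell, commute with tangential derivatives and use $(\mathbf L_1)$ with $\tau=\log t$. Normal derivatives are recovered there from the equation, since the boundary is non-characteristic. By \eqref{calc}, the interior commutators contribute $O(\|\dot W\|_s)$ to the source. The boundary commutators are $O(|W|_{s-1}+|\psi|_s)$ and are absorbed for large $K$. Summing over the cells gives
\begin{equation}\label{zone1}
K^{1/2}\|W\|_{s,\,|z|\geq1/3}+|W|_s+|\psi|_{s+1}\lesssim K^{-1/2}(\fm+\|W\|_s)+|g^a|_s+\bar\fn^2 .
\end{equation}

\subsection{Energy estimate near the material front}
For $|z|\leq\frac12$ we have $\LL[\bar U,\xi]W=F$, where
\[
F=-\theta f-\big((\bar c^{-2}-c_a^{-2})\D h^a+t(\dv^\xi-\dv)v^a,\ t(\nabla^\xi-\nabla)h^a\big).
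\]
Since $\curl^\xi\nabla^\xi=\curl\nabla=0$, we have $\curl^\xi(\nabla^\xi-\nabla)h^a=-(\curl^\xi-\curl)\nabla h^a$. This contains only first derivatives of $\xi$. By \eqref{xiest},
\begin{equation}\label{Fest}
K\|F\|_{s-1}+\|\D F\|_{s-1}+\|t\curl^\xi F_v\|_{s-1}\lesssim\fm .
\end{equation}
Let $Y=\zeta_2W$, where $\zeta_2(z)$ equals $1$ for $|z|\leq\frac13$ and $0$ for $|z|\geq\frac12$.

\begin{itemize}
\item {\bf Material derivatives.} For $i\leq s$, $\D^iY$ is continuous across $V^a$. So its energy identity has no interface term, and $K\|\D^iY\|_0\lesssim\|\LL\D^iY\|_0$. In $[\D^i,\LL]$, at least one $\D$ falls on each differentiated coefficient, and \eqref{xiest} controls $s-1$ derivatives of $\D\nabla\xi$. By \eqref{calc} and \eqref{Fest},
\begin{equation}\label{mat}
\sum_{i\leq s}K^{s-i}\|\D^iY\|_0\lesssim K^{-1}(\fm+\|W\|_s).
\end{equation}

\item {\bf Vorticity.} We have $\D(t\curl^\xi W_v)=t\curl^\xi F_v+[\D,t\curl^\xi]W_v$. The right side is $O(\fm+\|W\|_s)$ in $\|\cdot\|_{s-1}$. By \eqref{transport},
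\[
\|\zeta_2\,t\curl^\xi W_v\|_{s-1}\lesssim K^{-1}(\fm+\|W\|_s).
\]

\item {\bf Spatial derivatives.} Replacing $\nabla^\xi$ by $\nabla$ and $\bar c$ by $c_a$, we get
\begin{equation}\label{dc}
\|c_a^{-2}\D Y_h+t\dv Y_v\|_{s-1}+\|\D Y_v+t\nabla Y_h\|_{s-1}+\|t\curl Y_v\|_{s-1}\lesssim\mathfrak e,
\end{equation}
where $\mathfrak e=K^{-1}(\fm+\|W\|_s)+\bar\fn\|W\|_s$. Let $X$ be a continuous, piecewise smooth vector field on a time slice, supported in $|z|\leq\frac12$. In the piecewise Sobolev norms built from $t\nabla$,
\begin{equation}\label{ell}
\|t\nabla X\|_{H^j}\lesssim\|t\dv X\|_{H^j}+\|t\curl X\|_{H^j}+\|X\|_{H^j}.
\end{equation}
For $j=0$ this is the div-curl identity for compactly supported $H^1$ fields. Derivatives of $X$ tangent to $V^a$ are again continuous, so the case $j=0$ applies to them. The normal derivative of $X$ is a combination of its divergence, its curl and its tangential derivatives. Induction on the number of normal derivatives gives \eqref{ell}.

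Now apply $\D^i$ to the expressions in \eqref{dc} and use \eqref{ell} with $X=\D^iY_v$, where $i+j<s$. This bounds $j+1$ spatial derivatives of $\D^iY$ by $j$ spatial derivatives of $\D^{i+1}Y$. After multiplication by $K^{s-i-j-1}$, the error is $O(\mathfrak e+\|Y\|_{s-1})=O(\mathfrak e)$. Induction on $j$, starting from \eqref{mat}, yields
\begin{equation}\label{zone2}
\|Y\|_s\lesssim K^{-1}(\fm+\|W\|_s)+\bar\fn\|W\|_s .
\end{equation}
\end{itemize}

Add $K^{1/2}$ times \eqref{zone2} to \eqref{zone1}. For large $K_0$ and small $\delta_2$, the terms containing $\|W\|_s$ are absorbed. This proves Proposition \ref{prop:energy}. \qed

\section{Structural Stability of the $R$-$R$, $S$-$R$ and $S$-$S$ Configurations}

\subsection{Construction of the solution}
Fix $K\geq\max(K_0,k+1,16C_0^2)$, and then $\delta_3\leq\min(\delta_2/2,1/(4C_0))$. Since $f$ and $g^a$ are flat, we have $C_0(\|f\|_s+|g^a|_s)\leq\delta_3/2$ for small $T$ in case (a). In case (b), $K$ depends only on the planar solution, $k$ and $t^*$, and $\|f\|_s+|g^a|_s=O(\varepsilon)$ by Section \ref{sec:const}.

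Let $\mathfrak B$ be the set of triples $(\bar W,\bar w,\bar\psi)$ with $\bar\fn\leq\delta_3$ which vanish for $t\leq\delta$ and have $\bar W$ continuous across $V^a$. It is convex, and compact in the piecewise $C^2$ topology. Each element is a limit in norm of piecewise smooth triples of the same kind vanishing for $t\leq\delta/2$. Passing to the limit in Proposition \ref{prop:energy} gives a solution of \eqref{lin} with $[W]=0$ and $\fn\leq\delta_3$.

The coefficients of \eqref{lin} are piecewise Lipschitz. The $L^2$ estimate, obtained from $(\mathbf L_1)$ and the energy identity, shows that this solution is unique and vanishes for $t\leq\delta$. Thus
\[
(\bar W,\bar w,\bar\psi)\longmapsto(W,W|_{z=\pm z_\pm},\psi)
\]
maps $\mathfrak B$ to itself. It is continuous by uniqueness and compactness. Schauder's theorem gives a fixed point, and by \eqref{mainest},
\begin{equation}\label{final}
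\fn\leq2C_0(\|f\|_s+|g^a|_s).
\end{equation}

Let $\delta\to0$ along a subsequence. The limit satisfies \eqref{final}, \eqref{xi}, \eqref{RH}, and $\LL[U,\xi]U=f^a-f$. The right side vanishes for $|z|\leq1$.

Consider a side of type $R$. For $1\leq|z|\leq2$ we have $\xi=0$, and $U$ and $U^a$ solve the same equation. Hence $\LL[U^a,0]W=O(|W|)$ there. The flux through $H_\pm$ is outgoing by $(\mathbf A_2)$, and $W=0$ at $z=\pm2$. The weighted $L^2$ estimate gives $W=0$ in this region, provided $K_0$ was taken large. Therefore $U=U^R$ on $H_\pm$.

By \eqref{calc} and $K>k$, $W$ and $\xi$ are piecewise $C^k$ in $(t,x)$ up to $\Gamma$, and their derivatives of order at most $k$ vanish there. The map $x\mapsto x+\xi$ is a small Lipschitz perturbation of the identity. It carries $\{|z|\leq1\}$ onto the region between the two acoustic waves. By \eqref{xi}, it carries $V^a$ onto a material front $V$. Transport $U$ by this map, and glue it to the fans and to $U^e_\pm$. The result is a piecewise $C^k$ solution, continuous across $V$. In case (b), \eqref{final} and Section \ref{sec:const} give the $O(\varepsilon)$ bounds. This proves Theorem \ref{thm:main}. \qed

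\subsection{The role of the higher order compatibility conditions}

\begin{proposition}\label{prop:role}
Let $1\leq j<k$. The solution is $C^j$ across $V$ if and only if the two middle states of Lemma \ref{lem:formal} agree up to degree $j$ along $\Gamma$.
\end{proposition}

\begin{proof}
Necessity is clear. For sufficiency, suppose $U$ is $C^{i-1}$ across $V$, where $1\leq i\leq j$. Use $r-\phi_V$ as normal coordinate, and put $J=[\partial_r^iU]$ and $B=A(U,N)-\partial_t\phi_VI$. Differentiating \eqref{quasi} $i-1$ and $i$ times gives
\[
BJ=0,\qquad \partial_tJ+A(U,\ns)J+B[\partial_r^{i+1}U]=O(|J|).
\]
Pair the second equation with $A_0J$. The term with $B$ drops out because $A_0B$ is symmetric. Since $J=0$ at $t=0$, Gronwall's inequality gives $J=0$.
\end{proof}

\section{Structural Instability in the Presence of Slip}

We prove Theorem \ref{thm:non}. Write $x=x_1$, $y\in\mathbb T^{d-1}$ and $v=(v_1,v')$. Normalize $\rho_m=c_m=1$ and $u_m=0$. If there is a shock, we may assume that the side $+$ is of type $S$.

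Add to the data on the side $-$ a small tangential shear flow, which has bounded support and is constant near $x=0$. After a Galilean transformation, the tangential velocities near $\Gamma$ are $\pm\mathbf M$. By the hypotheses, an arbitrarily small shear gives
\begin{equation}\label{unst}
0<|\mathbf M\cdot\eta_0|<\sqrt2|\eta_0|\quad\text{for some }\eta_0\in\mathbb Z^{d-1}.
\end{equation}
For $d\geq3$, take $\eta_0$ nearly orthogonal to $\mathbf M$. Only a small neighborhood of $\Gamma$ will matter. We denote by $\bar U$ the planar solution with tangential velocities $\pm\mathbf M$.

\subsection{The dispersion relation}
For $\re s>0$ put
\[
m=\mathbf M\cdot\eta,\qquad s_\pm=s\pm im,\qquad \kappa_\pm=\sqrt{s_\pm^2+|\eta|^2},\qquad \Delta=s_+^2\kappa_-+s_-^2\kappa_+,\qquad \jb=1+|s|+|\eta| .
\]
We take the root with positive real part. Then $\re\kappa_\pm\geq\re s$, and $\arg\kappa_\pm$ lies between $0$ and $\arg s_\pm$.

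\begin{lemma}\label{lem:disp}
If $0<|m|<\sqrt2|\eta|$, then $\Delta$ has a real zero $s^*(\eta)\in(0,|m|)$, homogeneous of degree one. Otherwise put $s^*(\eta)=0$. For $\re s\geq1$ we have $|\Delta|\gtrsim\jb^{-3}\min(1,|s-s^*(\eta)|)$. There is an absolute constant $C_*$ such that $|s|^2(|\kappa_+|+|\kappa_-|)\leq C_*|\Delta|$ when $|s|\geq C_*|m|$.
\end{lemma}

\begin{proof}
With $\Delta'=s_+^2\kappa_--s_-^2\kappa_+$, one has
\[
\Delta\Delta'=4ims\big(s^4+2(m^2+|\eta|^2)s^2+m^2(m^2-2|\eta|^2)\big).
\]
The quartic has real roots in $s^2$. It has one root with $\re s>0$ if $0<|m|<\sqrt2|\eta|$, and none otherwise. It is positive at $s=|m|>0$. For real $s>0$ and $m\neq0$, $0<|\arg(s_+^2/\kappa_+)|<\pi$, so $\Delta'\neq0$. Hence the root is a zero of $\Delta$. Since $|\Delta'|\lesssim|m|\jb^3$ for $\re s\geq1$, the first bound follows, by continuity also for $m=0$.

If $|s|\gg|m|$, then $s_\pm^2/s^2$ is close to $1$. The numbers $\kappa_\pm$ either lie in one quadrant or both have small argument. Hence $|\kappa_++\kappa_-|\geq\frac12(|\kappa_+|+|\kappa_-|)$, which gives the second bound.
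\end{proof}

\subsection{The data}
Let $\omega_1$ be a large integer, and put $\omega_{j+1}=\omega_j^4$, $\varepsilon_j=\exp(-\omega_j^{1/4})$ and $T_j=\omega_j^{-1/2}$. Add to the data on the side $+$ the function
\begin{equation}\label{packets}
\sum_{j\geq1}\varepsilon_j\re\big(D(\omega_jx)e^{i\omega_j\eta_0\cdot y}\big).
\end{equation}
The profile $D\in C_c^\infty((0,\infty);\mathbb C^{d+1})$ is chosen in Lemma \ref{lem:amp}, independently of $\omega_1$. The sum is smooth, vanishes to infinite order at $x=0$, and tends to $0$ in $C^\infty$ as $\omega_1\to\infty$.

Suppose that a piecewise $C^k$ solution exists. By the recursions in Proposition \ref{prop:fan} and Lemma \ref{lem:formal},
\begin{equation}\label{flatk}
\text{its fronts and pieces agree with those of $\bar U$ up to order $k/2$ at $t=0$, $x=0$.}
\end{equation}
Fix a large $j$, write $\omega,\varepsilon,T$ for $\omega_j,\varepsilon_j,T_j$, and work on $[0,T]$. Put $s_0=s^*(\eta_0)$. A number $\gamma\in[\omega s_0-1,\omega s_0]$ will be chosen below. Constants may depend on the solution but not on $j$. The letter $\fa$ denotes exponents which are independent of $j$, of $k$ and of the solution.

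On each side of $V$ let $w=U-\bar U$, where the middle state of $\bar U$ is continued across $x=0$. For $t\leq T$, finite speed of propagation gives $w=0$ near $|x|=CT$, with $C$ large. The packets of index less than $j$ lie beyond that line, and we replace $w$ by $0$ there. Set
\[
\phi=\phi_V,\qquad \pi=p|_V-p(\rho_m),\qquad b=(\pi,\phi,\partial_t\phi,\nabla\phi).
\]
Write a shock as $\pm x=\sigma t+\psi$. Let $e(t)$ be the supremum of $|w^e|+|\nabla w^e|$ in a narrow sector around it, where $w^e$ is the exterior perturbation. The shock is supersonic relative to the exterior state, so packet $i$ meets this sector only for $t\approx1/\omega_i$. Hence $e(t)\lesssim\sum_{i\geq j}\varepsilon_i\omega_i^{\fa}\mathbf 1_{t\approx1/\omega_i}$.

Let $\fq(t)$ be the sum of the following terms:
\begin{itemize}
\item $\|b(t)\|_{L^2}^2+T^{-1}\mathbf 1_{t\geq T/2}$;
\item for a side of type $R$, $\|w(t)\|^2_{L^2}$ over that whole side;
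\item for a side of type $S$, $\|w(t)\|^2_{L^2}$ over the middle region, and $e(t)^2+\|(w|_{\rm shock},\partial\psi,\psi/t,\phi/t)\|_{L^2}^2$.
\end{itemize}
Put $\Q=\int_0^Tt^{-K}e^{-\gamma t}\fq\,dt$. Here $K=0$ if there is no shock. Otherwise $K$ is a large constant depending only on $\bar U$. We take $k\gg K$.

\subsection{Energy estimates in terms of the sheet}
When treating the side $+$ we use the frame in which its tangential velocity is zero.

\begin{lemma}\label{lem:en}
On a side of type $R$, for some $K_1$ depending only on $\bar U$,
\begin{equation}\label{outer}
\int_{|x|>t}\big(\omega(t+|x|)\big)^{-K_1}|w|^2\,dx\,dy\lesssim\varepsilon^2/\omega .
\end{equation}
On the side $-$ this integral vanishes. Moreover,
\begin{equation}\label{Qb}
\Q\lesssim\int_0^Tt^{-K-2}e^{-\gamma t}\|b\|_{L^2}^2\,dt+\omega^\fa\varepsilon^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let the side $+$ be of type $R$. For $x>t$ we have $\partial_tw+A(\bar U,\nabla)w=O(|w||\nabla U|)$. Put $\vartheta=t+x/C$, with $C$ twice the largest normal characteristic speed. For large $j$, $|\nabla U|+|\partial\bar U|\leq C'/\vartheta$, with $C'$ depending only on $\bar U$. The flux through $x=t$ is outgoing. So $\int_{x>t}\vartheta^{-K_1}A_0(\bar U)w\cdot w$ is non-increasing for large $K_1$. By \eqref{flatk} there is no contribution from the tip. This gives \eqref{outer}, and the side $-$ has zero data.

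Next let $\mathcal H=\frac12\rho|v-\bar v|^2+\int_{\bar\rho}^\rho(h(\rho')-\bar h)\,d\rho'$ be the relative energy. The relative energy identity \cite{Da} reads
\[
\partial_t\mathcal H+\dv\big(v\mathcal H+(p-\bar p)(v-\bar v)\big)=-\partial_x\bar v_1\big(\rho(v_1-\bar v_1)^2+p-\bar p-\bar c^2(\rho-\bar\rho)\big)\leq0 .
\]
The flux through $V$ is $\pi\partial_t\phi$. On a side of type $R$ this gives $\|w(t)\|^2\lesssim\varepsilon^2+\int_0^t\|b\|^2$. The term $\varepsilon^2$ occurs only on the side $+$, and then $K=0$.

On a side of type $S$, use this identity near $V$, with a cutoff in $x/t$. Near the shock, flatten the front and apply $(\mathbf L_1)$ on the cells of Section \ref{sec:energy}. The interior equation for $w$ is homogeneous, and the boundary source is $O(e)+o(1)(|w|+|\partial\psi|)$. For large $K$ the cutoff errors are absorbed, and for every $t_1\leq T$,
\[
\int_0^{t_1}t^{-K}\Big(t^{-1}\|w\|^2+\|(w|_{\rm shock},\partial\psi,\psi/t)\|^2\Big)dt\lesssim\int_0^{t_1}t^{-K}(\|b\|^2+e^2)\,dt .
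\]
The integrals are finite by \eqref{flatk}. Since $t_1$ is arbitrary, we may insert the decreasing factor $e^{-\gamma t}$ on both sides. Finally $T^{-\fa}e^{-\gamma T/2}\lesssim\varepsilon^2$. This proves \eqref{Qb}.
\end{proof}

\subsection{The waves arriving at the sheet}
Let $\chi=1-\theta(2t/T)$, and write $\hat g(s,\eta)=\iint\chi g\,e^{-st-i\eta\cdot y}dt\,dy$. Define the incoming and outgoing amplitudes
\[
J_\pm=\kappa_\pm\hat\pi\mp s_\pm^2\hat\phi,\qquad O_\pm=\kappa_\pm\hat\pi\pm s_\pm^2\hat\phi .
\]
Then
\begin{equation}\label{sheet}
\Delta\hat\phi=\kappa_+J_--\kappa_-J_+,\qquad O_\pm=J_\pm\pm2s_\pm^2\hat\phi .
\end{equation}
In the next lemma we write $s,\kappa$ for $s_+,\kappa_+$. Let $\mathbf w$ be the difference of the conservative variables $(\rho,\rho v)$, and let $F_i$ be the fluxes. The function
\[
\Psi=(s,-\kappa,-i\eta)e^{-st-\kappa x-i\eta\cdot y}
\]
solves the adjoint of the system linearized at the middle state $U_m$. Put $\mathrm{Err}=O\big(\jb^3\int_0^Te^{-t\re s}\fq\,dt\big)$.

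\begin{lemma}\label{lem:J}
Let $\re s\geq1$. If the side $+$ is of type $R$, then
\begin{equation}\label{JR}
J_+=\int_{t=0}\Psi\cdot\mathbf w+\iint_{x>t}\chi\sum_i\partial_i\Psi\cdot\big(F_i'(\bar U)-F_i'(U_m)\big)\mathbf w+\mathrm{Err}.
\end{equation}
If it is of type $S$, put $\zeta=s+\sigma\kappa$, $\varpi=\kappa+\sigma s$ and $s'=(\zeta+\sigma\varpi)/(1-\sigma^2)$. Then
\begin{equation}\label{JS}
J_+(s)=-\mathcal R\,O_+(s')-(1-\mathcal R)G+\mathrm{Err},\qquad G=\Big(\zeta\hat g_1+i\sigma\eta\cdot\hat g'+\frac{\sigma\mathsf f|\eta|^2}{\zeta}\hat g_0\Big)(\zeta,\eta).
\end{equation}
Here the $g$'s are those of \eqref{linRH} for $w^e|_{x=\sigma t}$. The function $\mathcal R(s,\eta)$ is bounded, homogeneous of degree zero, and never equal to $1$. The same formulas hold on the side $-$, where the integrals in \eqref{JR} and the term $G$ vanish.
\end{lemma}

\begin{proof}
We have $\partial_t\mathbf w+\sum\partial_i(F_i(U)-F_i(\bar U))=0$, and $F_i(U)-F_i(\bar U)=F_i'(\bar U)\mathbf w+O(|w|^2)$. The flux of this system through $V$ is exactly $(\partial_t\phi,\pi,-\pi\nabla\phi)$. Its pairing with $\chi\Psi|_{x=0}$ is $-J_++\mathrm{Err}$.

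For type $R$, test the system on $x>\phi$ with $\chi\Psi(t,x-\phi,y)$. The linear terms give \eqref{JR}. Every other term contains $\chi'$ or is quadratic in $(w,b)$, and involves at most two derivatives of $\Psi$.

For type $S$, test on the middle region with $\chi\Psi(t,X,y)$, where $X=\sigma t(x-\phi)/(\sigma t+\psi-\phi)$. Up to $\mathrm{Err}$, the flux through $V$ equals the flux through the shock. The latter is the transform at $(\zeta,\eta)$ of $\zeta v_1-\varpi h+i\sigma\eta\cdot v'$, where $(h,v)$ now denotes the trace of $w$. Use \eqref{linRH}, which holds up to quadratic terms, and $\varpi^2-\zeta^2=(1-\sigma^2)|\eta|^2$. We obtain
\[
-J_+(s)=\zeta^{-1}P(\zeta,-\varpi)\hat h+G+\mathrm{Err},\qquad P(\zeta,\varpi)=\tfrac{\sigma\varrho}2\varpi^2+\zeta\varpi+\big(a-\tfrac{\sigma\varrho}2\big)\zeta^2 .
\]
Repeat this with $(s,\kappa)$ replaced by $(s',-\kappa')$, where $\kappa'=\kappa(s')=(\varpi+\sigma\zeta)/(1-\sigma^2)$. This keeps $\zeta$ and changes the sign of $\varpi$. The new exponential is at most $e^{-t\re\zeta}$ for $0\leq X\leq\sigma t$. Hence
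\[
O_+(s')=\zeta^{-1}P(\zeta,\varpi)\hat h+G+\mathrm{Err}.
\]
By \eqref{convex} the coefficients of $P$ are positive, so its roots $\varpi/\zeta$ have negative real part. Since $\re(\varpi/\zeta)\geq0$, we get $|P(\zeta,\varpi)|\gtrsim|\zeta|^2+|\varpi|^2$. Eliminating $\hat h$ gives \eqref{JS}, with $\mathcal R=P(\zeta,-\varpi)/P(\zeta,\varpi)$ and $1-\mathcal R=2\zeta\varpi/P(\zeta,\varpi)$.
\end{proof}

\begin{lemma}\label{lem:bound}
One can choose $\gamma$ so that $|\hat\pi|+|\hat\phi|\lesssim\jb^\fa(\varepsilon+\Q)$ for $\re s=\gamma$ and all $\eta\in\mathbb Z^{d-1}$.
\end{lemma}

\begin{proof}
Each shock defines a map $\Phi_\pm:s\mapsto s'$, which we express in the original frame. With $q=(1+\sigma)/(1-\sigma)>1$, it multiplies $s_\pm+\kappa_\pm$ by $q$ and $\kappa_\pm-s_\pm$ by $q^{-1}$. Also $\re\Phi_\pm(s)\geq q\re s$ and $|\Phi_\pm(s)|\lesssim\jb$. For a word $I$ in these maps, let $s_I$ be the image of $s$. Without shocks there is only the empty word. With two shocks, $q$ now denotes the smaller of the two values.

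There is $n_0$ such that $|s_I|\geq C_*|m|$ for $|I|\geq n_0$. Indeed $|\kappa_\pm+s_\pm|\geq|\eta|\geq|\kappa_\pm-s_\pm|$, so $n$ applications of $\Phi_\pm$ give $|s_\pm|\geq\frac12(q^n-1)|\eta|$. This settles the case of one shock. For two shocks and small $\mathbf M$, it gives $n_0=1$.

Each of the finitely many words with $|I|<n_0$ is a power $\Phi_+^n$, possibly with $n=0$. In the frame of the side $+$, it has the left inverse
\[
F_n(s)=\tfrac12\big(q^{-n}(\kappa+s)-q^n(\kappa-s)\big),
\]
and $|F_n'|\lesssim\jb$ for $\re s\geq\frac12$. Since $\sum_\eta(1+|\eta|)^{-d}<\infty$, we can choose $\gamma\in[\omega s_0-1,\omega s_0]$ at distance $\gtrsim(1+|\eta|)^{-d}$ from the real part of the image of $s^*(\eta)$ under this inverse, for all $\eta$ and $n<n_0$. Then $|s_I-s^*(\eta)|\gtrsim\jb^{-d-1}$ for $\re s=\gamma$. By Lemma \ref{lem:disp}, $|\Delta(s_I,\eta)|\gtrsim\jb^{-\fa}$ for these words.

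By \eqref{sheet}, $O_\pm(s_I)$ is a linear combination of $J_+(s_I)$ and $J_-(s_I)$. The coefficients are $O(\jb^\fa)$ if $|I|<n_0$, and bounded by an absolute constant otherwise. We can therefore iterate \eqref{JS}. After $n$ steps the total coefficient is at most a constant times $C^n\jb^\fa$, with $C$ depending only on $\bar U$. By \eqref{flatk}, $|J_\pm(s_I)|\lesssim\langle s_I,\eta\rangle^2(\re s_I)^{-k/2}$. So the remainder tends to zero if $k$ is large.

For large $K$ and $t\leq1$ we have $\sum_nC^ne^{-q^n\gamma t}\lesssim t^{-K}e^{-\gamma t}$. Hence the errors sum to $O(\jb^\fa\Q)$. The sources sum to $O(\jb^\fa\omega^\fa\varepsilon)$, by \eqref{outer} or by the bound for $e$. Since $\omega\lesssim|s|$, we get $|J_\pm|\lesssim\jb^\fa(\varepsilon+\Q)$. Now use \eqref{sheet} and the definition of $J_+$.
\end{proof}

\subsection{Excitation of the unstable mode}

\begin{lemma}\label{lem:amp}
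One can choose $D$, and change $\mathbf M$ by an arbitrarily small amount, so that at $(s,\eta)=\omega(s_0,\eta_0)$,
\[
\omega^{-1}(\kappa_+J_--\kappa_-J_+)=\varepsilon(\mathcal A+o(1))+O(\omega^\fa\Q)\qquad(j\to\infty),
\]
with a constant $\mathcal A\neq0$.
\end{lemma}

\begin{proof}
{\bf Case 1: no shock.} Here $J_-=O(\omega^3\Q)$. For $x>t$ put
\[
\mathbf w_j(t,x)=\varepsilon^{-1}\int\mathbf w(t/\omega,x/\omega,y)e^{-i\omega\eta_0\cdot y}dy .
\]
By \eqref{outer}, $(t+x)^{-K_1/2}\mathbf w_j$ is bounded in $L^\infty_tL^2_x$. The quadratic parts of the fluxes tend to zero in $L^1_{\rm loc}$. So every weak limit solves the system linearized at $\bar U$, with tangential frequency $\eta_0$ and data a fixed multiple of $D$. The estimate in the proof of \eqref{outer} shows that this solution is unique, if $K_1$ is large. Denote it by $(h,v)$. It vanishes near the tip and is independent of $\mathbf M$.

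Since $\Psi$ decays exponentially, we can pass to the limit in the integrals of \eqref{JR}, divided by $\varepsilon$. After an integration by parts over $x>t$, the limit is the value at $s=s_0+i\mathbf M\cdot\eta_0$ of
\[
\mathcal J(s)=\int_0^\infty e^{-\zeta t}\big(\zeta\beta-i\eta_0\cdot v'\big)(t,t)\,dt,\qquad \zeta=s+\sqrt{s^2+|\eta_0|^2},\quad\beta=h/\bar c-v_1 .
\]
The energy flux gives polynomial $L^2$ bounds for these traces, so $\mathcal J$ is holomorphic for $\re s>0$.

Choose $D$ so that initially $h/\bar c+v_1=0$, $v'=0$, and $\beta$ is a bump of height $1$ supported in $[1,1+\mu]$. Let $\beta^0$ solve the transport equation for $\beta$ with the coupling terms omitted. Its support crosses the fan in bounded time, and its height stays bounded below. Its integral along a characteristic of either other family is $O(\mu)$. By Gronwall's inequality along characteristics, $\beta-\beta^0$ and the other components are $O(\mu)$ during this time.

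Thus $\beta(t,t)-\int_0^ti\eta_0\cdot v'(t',t')\,dt'$ is not identically zero for small $\mu$. Its Laplace transform is $\mathcal J/\zeta$, so $\mathcal J$ has isolated zeros. An arbitrarily small change of $|\mathbf M|$ avoids them and keeps \eqref{unst}.

{\bf Case 2: a shock on the side $+$.} Take $D=(0,\varphi,i\eta_0\varphi'/|\eta_0|^2)(x-L)$ with $\varphi\in C_c^\infty(0,1)$. The packet is then divergence free, and the linearized exterior flow transports it with velocity $-\mathsf f$. The nonlinear correction and the later packets contribute $o(\varepsilon)$. Since $\sigma+\mathsf f=\varrho\sigma$, in the rescaled variables $G/\varepsilon$ tends to a non-zero multiple of
\[
G_L(\zeta)=\Big((1-\varrho^{-1})\zeta+\frac{\sigma\mathsf f|\eta_0|^2}\zeta\Big)e^{-\zeta L/(\varrho\sigma)}\int e^{-\zeta t}\varphi(\varrho\sigma t)\,dt .
\]
The first factor has positive real part.

Run the iteration of Lemma \ref{lem:bound} from $s=\omega s_0\geq\gamma$. For non-empty $I$ we have $\re s_I\geq q\omega s_0$, so $\Delta(s_I)\neq0$. The coefficients are independent of $\omega$ by homogeneity. We obtain the stated formula with
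\[
\mathcal A=\sum_Ic_IG_L(\zeta_I),\qquad |c_I|\lesssim C^{|I|},\qquad c_\emptyset\neq0 .
\]
Here $\zeta_I$ is the value of $s_++\sigma\kappa_+$ at $(s_I/\omega,\eta_0)$, and $\re\zeta_I\geq q^{|I|}s_0$.

We claim that $\re\zeta_I>\re\zeta_\emptyset$ for all non-empty $I$. With one shock, $\Phi_+$ increases both $\re s_+$ and $\re\kappa_+$. With two shocks, consider first $\mathbf M=0$ and $s=0$. Then $\zeta_\emptyset=\sigma|\eta_0|$, and the other $\zeta_I$ are real and strictly larger. For small $\mathbf M$ we have $s_0<|\mathbf M||\eta_0|$. The claim follows by continuity for words of bounded length. For longer words it follows from $\re s_I\gtrsim q^{|I|}\omega|\eta_0|$.

Choose $\varphi$ with $G_0(\zeta_\emptyset)\neq0$. For large $L$ the empty word dominates the series, so $\mathcal A\neq0$.
\end{proof}

\subsection{The contradiction}
Let $\tilde b=(\chi\pi,\chi\phi,\partial(\chi\phi))$, extended by zero to $\mathbb R\times\mathbb T^{d-1}$. By Plancherel's theorem and Lemma \ref{lem:bound},
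\[
\iint(e^{-\gamma t}\tilde b)\cdot(t^{-K-2}\tilde b)\,dt\,dy\lesssim\omega^\fa(\varepsilon+\Q)\,\|t^{-K-2}\tilde b\|_{H^{\fa+d}} .
\]
By \eqref{flatk}, the last norm is $O(T^{k/2-\fa})$, with a larger $\fa$. Since $T=\omega^{-1/2}$ and $\tilde b=b$ for $t\leq T/2$, \eqref{Qb} gives
\[
\Q\lesssim\omega^{\fa-k/4}(\varepsilon+\Q)+\omega^\fa\varepsilon^2 .
\]
If $k>4\fa$, then $\Q\lesssim\omega^{\fa-k/4}\varepsilon$ for large $j$. Fix $k$ so large that the last term in Lemma \ref{lem:amp} is $o(\varepsilon)$. The exponents are uniform for $\mathbf M$ in a bounded set, which is taken small in case 2). They do not depend on $D$, $\eta_0$ or $\omega_1$, so one $k$ serves for all the perturbations.

At $(s,\eta)=\omega(s_0,\eta_0)$ we have $\Delta=0$. By \eqref{sheet}, $\kappa_+J_--\kappa_-J_+=0$. Letting $j\to\infty$ in Lemma \ref{lem:amp} gives $\mathcal A=0$, a contradiction. This proves Theorem \ref{thm:non}. \qed

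\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, \textit{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989), 173--230.
\bibitem{BS} S. Benzoni-Gavage and D. Serre, \textit{Multi-dimensional Hyperbolic Partial Differential Equations}, Oxford University Press, 2007.
\bibitem{Be} M. B\'ezard, \textit{Probl\`eme de Riemann g\'en\'eralis\'e pour un syst\`eme de lois de conservation vraiment non lin\'eaire multidimensionnel}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (1990), 1--11.
\bibitem{BL} A. T. Bui and D. Li, \textit{Double shock fronts for hyperbolic systems of conservation laws in multidimensional space}, Trans. Amer. Math. Soc. 316 (1989), 233--250.
\bibitem{CL} S. Chen and D. Li, \textit{Cauchy problem with general discontinuous initial data along a smooth curve for 2-d Euler system}, J. Differential Equations 257 (2014), 1939--1988.
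\bibitem{CS} J.-F. Coulombel and P. Secchi, \textit{Nonlinear compressible vortex sheets in two space dimensions}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008), 85--139.
\bibitem{Da} C. Dafermos, \textit{Hyperbolic Conservation Laws in Continuum Physics}, third edition, Springer, 2010.
\bibitem{FM} J. A. Fejer and J. W. Miles, \textit{On the stability of a plane vortex sheet with respect to three-dimensional disturbances}, J. Fluid Mech. 15 (1963), 335--336.
\bibitem{Fr} G. Fraley, \textit{Rayleigh--Taylor stability for a normal shock wave--density discontinuity interaction}, Phys. Fluids 29 (1986), 376--386.
\bibitem{Gu} O. Gu\`es, \textit{Probl\`eme mixte hyperbolique quasi-lin\'eaire caract\'eristique}, Comm. Partial Differential Equations 15 (1990), 595--645.
\bibitem{Ha} E. Harabetian, \textit{A convergent series expansion for hyperbolic systems of conservation laws}, Trans. Amer. Math. Soc. 294 (1986), 383--424.
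\bibitem{JL} J. Jia and T. Luo, \textit{Multi-dimensional structural stability of mixed Riemann configurations containing centered rarefaction waves and surfaces of discontinuities of gas dynamics}, arXiv:2603.14696.
\bibitem{JL2} J. Jia and T. Luo, \textit{Multi-dimensional centered rarefaction waves of gas dynamics with vacuum states}, arXiv:2610.18177.
\bibitem{Kr} H.-O. Kreiss, \textit{Initial boundary value problems for hyperbolic systems}, Comm. Pure Appl. Math. 23 (1970), 277--298.
\bibitem{Li1} D. Li, \textit{Rarefaction and shock waves for multidimensional hyperbolic conservation laws}, Comm. Partial Differential Equations 16 (1991), 425--450.
\bibitem{Li2} D. Li, \textit{Compatibility of jump Cauchy data for non-isentropic Euler equations}, J. Math. Anal. Appl. 425 (2015), 565--587.
\bibitem{Lin} H. Lindblad, \textit{Well posedness for the motion of a compressible liquid with free surface boundary}, Comm. Math. Phys. 260 (2005), 319--392.
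\bibitem{LY1} T.-W. Luo and P. Yu, \textit{On the stability of multi-dimensional rarefaction waves I: the energy estimates}, Ann. of Math. 202 (2025), 631--752.
\bibitem{LY2} T.-W. Luo and P. Yu, \textit{On the stability of multi-dimensional rarefaction waves II: existence of solutions and applications to the Riemann problem}, Ann. of Math. 202 (2025), 753--855.
\bibitem{Ma1} A. Majda, \textit{The stability of multidimensional shock fronts}, Mem. Amer. Math. Soc. 41 (1983), no. 275.
\bibitem{Ma2} A. Majda, \textit{The existence of multidimensional shock fronts}, Mem. Amer. Math. Soc. 43 (1983), no. 281.
\bibitem{Me1} G. M\'etivier, \textit{Interaction de deux chocs pour un syst\`eme de deux lois de conservation, en dimension deux d'espace}, Trans. Amer. Math. Soc. 296 (1986), 431--479.
\bibitem{Me2} G. M\'etivier, \textit{Stability of multidimensional shocks}, in Advances in the Theory of Shock Waves, Birkh\"auser, 2001, 25--103.
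\bibitem{Me3} G. M\'etivier, \textit{Remarks on the well-posedness of the nonlinear Cauchy problem}, Contemp. Math. 368 (2005), 337--356.
\bibitem{Mi} J. W. Miles, \textit{On the disturbed motion of a plane vortex sheet}, J. Fluid Mech. 4 (1958), 538--552.
\bibitem{Re} A. D. Rendall, \textit{Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations}, Proc. Roy. Soc. London Ser. A 427 (1990), 221--239.
\bibitem{ST} M. Sabl\'e-Tougeron, \textit{Ondes de gradients multidimensionnelles}, Mem. Amer. Math. Soc. 106 (1993), no. 511.
\bibitem{Se} P. Secchi, \textit{Well-posedness of characteristic symmetric hyperbolic systems}, Arch. Rational Mech. Anal. 134 (1996), 155--197.
\bibitem{XZ} B. Xie and B. Zhao, \textit{Ill-posedness of the Kelvin--Helmholtz problem for compressible Euler fluids}, arXiv:2407.01938.
\end{thebibliography}
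\end{document}
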